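# On the approximability of coloring $H$-graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $H$-graph is an intersection graph of connected pieces of a subdivision of a fixed graph $H$. Fomin, Golovach and Raymond used mim-width and minimal separators to explain why many optimization problems are polynomial on these graphs. Coloring is not among them. It has been known since 1980 to be NP-hard when $H$ is a cycle, that is, on circular-arc graphs. To our knowledge, the existence of a polynomial-time approximation scheme has remained open even in this case.

We show that no such scheme exists unless P = NP. For an absolute constant $\varepsilon>0$, it is NP-hard to distinguish circular-arc graphs of chromatic number $L$ from those of chromatic number above $(1+\varepsilon)L$, where $L$ is linear in the number of vertices. This gives a dichotomy: coloring $H$-graphs is polynomial if $H$ is a forest, and has no approximation scheme, even an asymptotic one, for any other $H$.

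The main ingredient is a PCP theorem for formulas whose clauses are wired to their variables by a constant number of order-preserving maps. It also excludes an approximation scheme for Maximum Independent Set on graphs of bounded degree and bounded queue number.

## 1 Introduction

Bíró, Hujter and Tuza [5] arrived at $H$-graphs while studying how to extend partial colorings of interval graphs. Given a host graph $H$, one subdivides its edges, selects connected subgraphs of the result, and takes their intersection graph. A single edge as host gives the interval graphs, trees give the chordal graphs, and a cycle gives the circular-arc graphs.

Much of the algorithmic theory of interval graphs survives for every fixed host. Chaplick et al. [9] gave polynomial algorithms for Independent Set, for Dominating Set, and for coloring with a fixed number of colors. Fomin, Golovach and Raymond [16] found two general reasons for such results: $H$-graphs have bounded mim-width, and they have polynomially many minimal separators.

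Neither reason applies to the chromatic number. Garey, Johnson, Miller and Papadimitriou [18] proved that Coloring is NP-hard on circular-arc graphs, which have mim-width at most 2 [3] and $O(n^2)$ minimal separators. Their theorem leaves room for algorithms that waste only a few colors, and this paper addresses the following question.

* For which hosts $H$ can $H$-graphs be colored almost optimally in polynomial time?

For forests the problem is solved exactly [19]. The next case, the cycle, has been studied since Tucker [25] gave a 2-approximation in 1975. Karapetyan [21] obtained the ratio $3/2$. Kumar [22] obtained the ratio $1+1/e+o(1)$ with a randomized algorithm, provided that the chromatic number grows faster than $\log n$. We know of no earlier lower bound beyond the NP-hardness of the exact problem. Such a bound cannot come from a gap such as "3 colors or 4", because every fixed number of colors can be handled in polynomial time [18].

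We answer the question for all hosts. **There is an absolute constant $\varepsilon>0$ such that approximating the chromatic number of circular-arc graphs within a factor $1+\varepsilon$ is NP-hard** (Theorem 6). The hard instances have linear chromatic number, so allowing an additive error does not help. Hence, unless P = NP, forests are the only hosts that admit an approximation scheme (Theorem 7). We also exclude a scheme for the problem that motivated [5], precoloring extension on interval graphs. Our $\varepsilon$ is very small, and the optimal ratio remains open.

The reduction of [18], and its short version by Marx [23], encode disjoint paths in an acyclic digraph. The vertices are placed on the circle and the edges become arcs. A color follows a path and returns to its start along an arc that represents the demand. Spare colors damage this encoding, since they let a color wait, and thereby jump from a vertex to any later one.

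We make jumping useless in two steps. First, the vertices are grouped into a constant number of zones, so that few colors can afford to jump between zones. Second, the edges between two zones preserve order. A color that jumps forward inside a zone can then never fall back in time to meet its demand. To build such a digraph we need a positive answer to a second question.

* Does satisfiability remain hard to approximate when the clauses are wired to the variables by a constant number of increasing maps?

Sending the values of the variables through a routing network produces such a wiring, but it dilutes the gap by a logarithmic factor. We show that a constant gap can be kept (Theorem 5). We first construct a probabilistically checkable proof (PCP) whose queries are triangular shifts of a product of cyclic groups. We then unroll the groups into a box of integers, where these shifts become increasing maps. Finally, we reduce the degrees with the monotone expanders of Bourgain and Yehudayoff [8].

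Several ingredients are borrowed. The PCP uses the composition method and low-degree test of [1, 2], together with proofs of proximity [4, 10, 12]. PCPs with a different prescribed algebraic structure were built by Dinur and Meir [11]. The degree reduction is that of Papadimitriou and Yannakakis [24], and Dvir and Wigderson [14] showed that replacement products preserve monotonicity. Our variable and clause gadgets go back to Even, Itai and Shamir [15]. Table 1 places the results among earlier ones.

| Problem | Graphs | Complexity | Ref. |
|---|---|---|---|
| Coloring | $H$ is a forest | polynomial | [19] |
| | $H$ is a cycle | $3/2$-approximation | [21] |
| | $H$ has a cycle | NP-hard | [18] |
| | $H$ has a cycle | no asymptotic PTAS | Theorem 7 |
| Precoloring Extension | interval | NP-hard | [5] |
| | interval | no PTAS | Corollary 2 |
| Maximum $k$-Colorable Subgraph | $H$ has a cycle | no PTAS | Corollary 2 |
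| Maximum Independent Set | bounded degree and queue number | no PTAS | Corollary 1 |

*Table 1: Summary of results. The lower bounds assume P ≠ NP, and $k$ is part of the input.*

**Organization of the paper.** Section 2 fixes the terminology. Section 3 constructs the PCP, and Section 4 turns it into a formula wired by increasing maps. Section 5 derives the results on coloring, using only Theorem 5 from the preceding sections.

## 2 Definitions

**Basics.** We write $[n]=\{1,\dots,n\}$ and take logarithms in base 2. The order, chromatic number and clique number of a graph $G$ are $|G|$, $\chi(G)$ and $\omega(G)$. *Increasing* always means strictly increasing. Products of linear orders are ordered lexicographically, with the first coordinate most significant. The *distance* between two strings or functions is the fraction of positions at which they differ.

**$H$-graphs.** A host $H$ may have parallel edges, and two parallel edges form a cycle. A *representation* of $G$ assigns to each vertex a connected subgraph of one subdivision of $H$, called its *model*, so that two vertices are adjacent exactly when their models meet. On a circle we use half-open arcs. Shortening them slightly gives closed arcs with the same intersection graph.

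**Approximation.** A *PTAS* provides, for every $\delta>0$, a polynomial-time algorithm with ratio $1+\delta$. An *asymptotic PTAS* may in addition make an additive error depending on $\delta$.

**Track formulas.** The following notion describes the wiring that we need.

**Definition 1.** A *$K$-track formula* is a CNF formula, possibly with repeated clauses, together with the following structure.

* The variables are partitioned into at most $K$ linearly ordered *tracks*. A *port* is the set of all positive literals of one track, or of all its negative literals, ordered like the track.
* The clauses are partitioned into at most $K$ linearly ordered *families*.
* Each family $\mathcal C$ has a nonempty set of ports. For each such port $\lambda$ there is an increasing map $C\mapsto\lambda(C)$ from $\mathcal C$ to $\lambda$. The literals of a clause $C\in\mathcal C$ are exactly these $\lambda(C)$.

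The *size* of the formula is its total number of variables and clauses.

Note that a clause has at most $2K$ literals, and that a literal occurs in at most one clause of each family.

## 3 PCPs can be built from shears

In this section we prove a PCP theorem in which every query has a triangular form (Theorem 3). The constraints themselves stay arbitrary. We begin with the notions specific to this construction.

**Definition 2 (shear).** A *space of rank $\rho$* is a group $\Omega=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_\rho}$. A *shear* is a map $\pi\colon\Omega\to\Omega$ of the form
$$\pi(x)_j=x_j+a_j(x_1,\dots,x_{j-1})\qquad(j\in[\rho]),$$
where the $a_j$ are arbitrary functions. For $I\subseteq[\rho]$, we let $\Omega_I$ be the product of the factors indexed by $I$, and $x|_I$ the projection of $x$ to it.

**Definition 3 (shear system).** A *shear system* $\mathcal S$ with $q$ queries and width $b$ consists of:

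* a space $\Omega$;
* a set of *tables*, each table $k$ having a set $I_k$ of coordinates;
* for each query $c\in[q]$, a table $k_c$ and a shear $\pi_c$, where every table is used by some query;
* for each $x\in\Omega$, a Boolean circuit $\phi_x$ with $qb$ inputs and at most $b$ gates.

An *assignment* chooses a function $F_k\colon\Omega_{I_k}\to\{0,1\}^b$ for each table. Put $y_c(x)=\pi_c(x)|_{I_{k_c}}$. The *test* $x$ passes if
$$\phi_x\bigl(F_{k_1}(y_1(x)),\dots,F_{k_q}(y_q(x))\bigr)=1.$$
We denote by $\operatorname{unsat}(\mathcal S)$ the least possible fraction of failing tests, and call $\mathcal S$ *satisfiable* if it is zero.

Shear systems are written out explicitly, with each shear given by its list of values. We use two known results. The first is the existence of PCPs of proximity.

**Theorem 1 ([4, 10, 12]).** *For every $\delta>0$ there are $\eta>0$ and a polynomial-time algorithm that turns a Boolean circuit $C$ into a 3-CNF formula $\Psi$, whose variables include the inputs of $C$, such that:*

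1. *every input accepted by $C$ extends to a satisfying assignment of $\Psi$;*
2. *if an assignment violates less than an $\eta$ fraction of the clauses, then its restriction to the inputs is within distance $\delta$ of an input accepted by $C$.*

The second is the line-versus-point test.

**Theorem 2 ([1]; see also [17]).** *There are constants $\alpha\ge2$ and $\delta_0>0$ with the following property. Let $d,m\ge1$, let $\mathbb F$ be a finite field with at least $\alpha d^3$ elements, and let $f\colon\mathbb F^m\to\mathbb F$. For $u,v\in\mathbb F^m$, let $g_{u,v}$ be a univariate polynomial of degree at most $d$. If*
$$\Pr_{u,v,t}\bigl[g_{u,v}(t)\ne f(u+tv)\bigr]\le\delta\le\delta_0$$
*for uniform $u,v\in\mathbb F^m$ and $t\in\mathbb F$, then $f$ is within distance $2\delta$ of a polynomial of total degree at most $d$.*

The next lemma reduces the width while keeping all queries shears. A bit is stored as the value of a homogeneous polynomial at a *direction*. It can then be read from any line with that direction, so translations suffice to retrieve it.

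**Lemma 1.** *For every $q$ there is $\gamma>0$ such that the following holds. Let $\mathcal S$ be a shear system with $q$ queries, space $\Omega$ and width $b\ge16$. One can construct a shear system $\mathcal S'$ with $2q+5$ queries and space $\Omega\times\Omega'$ such that $\mathcal S'$ is satisfiable if $\mathcal S$ is, and*
$$\operatorname{unsat}(\mathcal S')\ge\gamma\operatorname{unsat}(\mathcal S).$$
*Either of the following sets of bounds can be achieved:*

*(a) $|\Omega'|=b^{O(1)}$, the rank of $\Omega'$ is $O(\log b/\log\log b)$, and $\mathcal S'$ has width $(\log b)^{O(1)}$;*

*(b) $|\Omega'|=2^{b^{O(1)}}$, the rank of $\Omega'$ is $b^{O(1)}$, and $\mathcal S'$ has width $O(1)$.*

*In both cases $|\Omega'|\ge b$, and the running time is polynomial in $|\Omega'|$ and the size of $\mathcal S$. The implicit constants depend only on $q$.*

*Proof.* Take an explicit linear code $E\colon\{0,1\}^b\to\{0,1\}^\ell$ with $\ell=O(b)$ whose minimum distance is at least an absolute constant $\Delta>0$ [20]. For $x\in\Omega$, build a circuit of size $b^{O(1)}$, with $q$ input blocks of length $\ell$, that accepts exactly the strings
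$$(E(\sigma_1),\dots,E(\sigma_q))\quad\text{with}\quad\phi_x(\sigma_1,\dots,\sigma_q)=1.$$
Apply Theorem 1 to it with $\delta=\Delta/(4q)$, obtaining a constant $\eta$ and a formula $\Psi_x$.

Choose $R,M=b^{O(1)}$, with $R\ge b$, that bound the numbers of variables and of clauses of every $\Psi_x$. Number the variables of $\Psi_x$ by elements of $[R]$. Repeat its clauses cyclically to get a list indexed by $\mathbb Z_M$. An assignment violating a fraction $\beta$ of this list violates at most a fraction $2\beta$ of $\Psi_x$.

**Directions.** We choose integers $d,m\ge1$, a prime $p$ with $\alpha d^3\le p\le 2\lceil\alpha d^3\rceil$, and vectors $e_1,\dots,e_R\in\mathbb F_p^m$ with the following property:

> For every $z\in\{0,1\}^R$ there is a homogeneous polynomial $P$ of degree $d$, possibly zero, with $P(e_s)=z_s$ for all $s\in[R]$.

For (b), take $d=1$, $m=R$ and the unit vectors.

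For (a), let $h=\lceil\log R\rceil$, $m=1+\lceil\log R/\log h\rceil$ and $d=(m-1)(h-1)$. Then $p\ge 2d\ge h$ and $h^{m-1}\ge R$. Take for the $e_s$ distinct points of $\{1\}\times\{0,\dots,h-1\}^{m-1}$. Interpolating on the grid gives a polynomial of total degree at most $d$ in the last $m-1$ coordinates. We homogenize it with the first coordinate. Here $p=(\log b)^{O(1)}$ and $p^m=b^{O(1)}$.

We will use the following identity. If $P$ has degree at most $d$ and $P_d$ is its homogeneous part of degree $d$, then for all $u,e\in\mathbb F_p^m$,
$$\text{the coefficient of }T^d\text{ in }P(u+Te)\text{ is }P_d(e).\tag{1}$$

**The new system.** Let
$$\Omega'=\mathbb Z_\ell\times\mathbb Z_M\times\mathbb F_p\times\mathbb F_p^m\times\mathbb F_p^m,$$
and write the elements of $\Omega\times\Omega'$ as $(x,i,j,t,v,u)$, in this order. The tables are:

* a bit $Y_k(y,i)$, where $y\in\Omega_{I_k}$, for each old table $k$;
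* a field element $f(x,u)$;
* a tuple $g(x,i,j,v,u)=(g_0,\dots,g_{q+3})$ of univariate polynomials of degree at most $d$.

The table $g$ does not depend on $t$. All entries are written in binary and padded to a common length, and an invalid string is read as a fixed default value.

A test $(x,i,j,t,v,u)$ uses $q+4$ directions. The first is $D_0=v$. For $c\in[q]$, the direction $D_c$ is the vector $e_s$ of the $i$-th variable in the $c$-th input block of $\Psi_x$. Finally, $D_{q+1},D_{q+2},D_{q+3}$ are the vectors of the three variables of clause $j$ of $\Psi_x$.

The test reads the entry $g(x,i,j,v,u)$, the $q+4$ values $f(x,u+tD_a)$, and the $q$ bits $Y_{k_c}(y_c(x),i)$. Let $\theta_a=1$ if the coefficient of $T^d$ in $g_a$ is nonzero, and $\theta_a=0$ otherwise. The test passes if:

1. $g_a(t)=f(x,u+tD_a)$ for every $a$;
2. $\theta_c=Y_{k_c}(y_c(x),i)$ for every $c\in[q]$;
3. the values $\theta_{q+1},\theta_{q+2},\theta_{q+3}$ satisfy clause $j$.

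All $2q+5$ queries are shears followed by projections. The query to $g$ uses the identity. A query to $Y_{k_c}$ applies $\pi_c$ to $x$ and fixes the other coordinates. A query to $f$ adds to $u$ the vector $tD_a$, which depends only on coordinates preceding $u$.

The labels and the circuit of a test have size polynomial in $d$ and $\log p$. The space $\Omega'$ has rank $2m+3$ and $\ell Mp^{2m+1}$ elements. This gives the bounds in (a) and (b).

**Claim 1.** *If $\mathcal S$ is satisfiable, then so is $\mathcal S'$.*

*Proof.* Given a satisfying assignment $(F_k)$, let $Y_k(y,\cdot)=E(F_k(y))$. For each $x$, extend the $q$ codewords of the labels read by $x$ to a satisfying assignment of $\Psi_x$. Let $P^x$ be a homogeneous polynomial of degree $d$ taking these values on the $e_s$. Set $f(x,u)=P^x(u)$ and $g_a(T)=P^x(u+TD_a)$. Condition 1 holds by definition, and conditions 2 and 3 follow from (1). ⌟

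Choose $\gamma\in(0,\delta_0]$ so small that $\beta=\gamma+6(q+3)\gamma$ is less than both $\eta/2$ and $\Delta/4$. Given any assignment of $\mathcal S'$, let $F_k(y)$ be a label whose codeword is nearest to $Y_k(y,\cdot)$.

**Claim 2.** *If less than a fraction $\gamma$ of the tests in $\{x\}\times\Omega'$ fail, then the test $x$ of $\mathcal S$ passes under $(F_k)$.*

*Proof.* For some pair $(i,j)$, condition 1 with $a=0$ fails with probability at most $\gamma$ over $(t,v,u)$. By Theorem 2, $f(x,\cdot)$ is within distance $2\gamma$ of a polynomial $P$ of degree at most $d$.

Now take a uniform element of $\Omega'$ and fix $a\ge1$. The point $u+tD_a$ is uniform, so $g_a(t)\ne P(u+tD_a)$ with probability at most $3\gamma$. Neither $g_a$ nor $D_a$ depends on $t$. Two distinct polynomials of degree at most $d$ differ on at least half of $\mathbb F_p$, since $p\ge2d$. Hence the polynomials $g_a(T)$ and $P(u+TD_a)$ are distinct with probability at most $6\gamma$.

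It follows that, with probability at least $1-\beta$, the test passes and $g_a(T)=P(u+TD_a)$ for all $a\ge1$.

Define $z_s=1$ if $P_d(e_s)\ne0$, and $z_s=0$ otherwise. By (1), in the event just described each $\theta_a$ with $a\geq 1$ is the value of $z$ on the corresponding variable. Therefore $z$ violates at most a fraction $2\beta<\eta$ of $\Psi_x$, and its $c$-th input block is within distance $\beta$ of $Y_{k_c}(y_c(x),\cdot)$.

By Theorem 1, there are labels $\sigma_1,\dots,\sigma_q$ accepted by $\phi_x$ such that the $c$-th block of $z$ is within distance $q\delta=\Delta/4$ of $E(\sigma_c)$. So $Y_{k_c}(y_c(x),\cdot)$ is at distance less than $\Delta/2$ from $E(\sigma_c)$. This forces $F_{k_c}(y_c(x))=\sigma_c$ for every $c$. ⌟

Claim 2 gives $\operatorname{unsat}(\mathcal S')\ge\gamma\operatorname{unsat}(\mathcal S)$, which completes the proof of Lemma 1. □

**Theorem 3.** *There are constants $q$, $b$ and $\gamma_1>0$, and a polynomial-time algorithm that maps a Boolean circuit $\phi$ of size $n\geq 16$ to a shear system $\mathcal S$ with $q$ queries and width $b$, such that:*

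* *$\mathcal S$ is satisfiable if $\phi$ is, and $\operatorname{unsat}(\mathcal S)\ge\gamma_1$ otherwise;*
* *the space $\Omega$ of $\mathcal S$ and its rank $\rho$ satisfy $|\Omega|\ge n$ and $(\rho+1)^\rho=n^{O(1)}$.*

*Proof.* View $\phi$ as a shear system of width $n$ with one query and a one-point space. Its value of $\operatorname{unsat}$ is 0 or 1.

Apply Lemma 1(a) twice, padding the width to at least 16 if necessary. The width drops to $(\log n)^{O(1)}$ and then to $(\log\log n)^{O(1)}$. The space has polynomial size and rank $O(\log n/\log\log n)$.

Now apply Lemma 1(b). The width becomes constant. The size of the space is multiplied by $2^{(\log\log n)^{O(1)}}=n^{o(1)}$, and the rank grows by $(\log\log n)^{O(1)}$. Thus $\rho=O(\log n/\log\log n)$, which gives the bound on $(\rho+1)^\rho$. Each of the three steps loses only a constant factor in $\operatorname{unsat}$. □

## 4 Track formulas are hard to approximate

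A shear need not be increasing, since it may wrap around in each of its $\rho$ coordinates. We remove the wrapping by laying many overlapping copies of the system in a box of integers (Lemma 2). We then reduce the degrees to obtain a track formula (Theorem 5).

Let $\mathcal S$ be a shear system on $\Omega=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_\rho}$, with $\rho\ge1$. Define
$$W=\prod_{j=1}^\rho\{0,\dots,\rho n_j-1\},\qquad U=\prod_{j=1}^\rho\{0,\dots,(\rho+1)n_j-1\}.$$
Then
$$|U|=(\rho+1)^\rho\,|\Omega|\qquad\text{and}\qquad|U|=(1+1/\rho)^\rho\,|W|\le3|W|.\tag{2}$$
For an integer vector $w$, let $\bar w\in\Omega$ be its vector of residues.

**Lemma 2.** *One can compute, in time polynomial in $|U|$ and the size of $\mathcal S$, increasing maps $\psi_{c,r}\colon W\to U$ for $c\in[q]$ and $r\in\Omega$ with the following property. Given a function $X_k\colon U\to\{0,1\}^b$ for each table $k$, call a pair $(r,w)\in\Omega\times W$ satisfied if*
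$$\phi_{\bar w+r}\bigl(X_{k_1}(\psi_{1,r}(w)),\dots,X_{k_q}(\psi_{q,r}(w))\bigr)=1.$$
*If $\mathcal S$ is satisfiable, then some choice of $(X_k)$ satisfies all pairs. Every choice leaves at least a fraction $\operatorname{unsat}(\mathcal S)$ of the pairs unsatisfied.*

*Proof.* For $w\in W$, a table $k$ and $y\in\Omega_{I_k}$, define a point $\operatorname{pos}_k(w,y)\in U$ as follows. If $j\in I_k$, its $j$-th coordinate is the unique integer in $[w_j,w_j+n_j)$ with residue $y_j$. If $j\notin I_k$, its $j$-th coordinate is $w_j$. Set
$$\psi_{c,r}(w)=\operatorname{pos}_{k_c}\bigl(w,\;y_c(\bar w+r)\bigr).$$

Let $a_1,\dots,a_\rho$ be the functions defining the shear $\pi_c$. For $j\in I_{k_c}$ we have
$$\psi_{c,r}(w)_j=w_j+\Bigl(\bigl(r_j+a_j(\bar w_1+r_1,\dots,\bar w_{j-1}+r_{j-1})\bigr)\bmod n_j\Bigr).$$
For the other $j$ we have $\psi_{c,r}(w)_j=w_j$. In both cases, $\psi_{c,r}(w)_j-w_j$ depends only on $w_1,\dots,w_{j-1}$. So if $w<w'$ first differ in coordinate $j$, their images also first differ in coordinate $j$, and in the same direction. Hence $\psi_{c,r}$ is increasing.

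If $(F_k)$ satisfies $\mathcal S$, put $X_k(u)=F_k(\bar u|_{I_k})$. Then $X_k(\operatorname{pos}_k(w,y))=F_k(y)$, so all pairs are satisfied.

Conversely, take any $(X_k)$ and fix $w\in W$. The functions $F^w_k(y)=X_k(\operatorname{pos}_k(w,y))$ form an assignment of $\mathcal S$. The pair $(r,w)$ is satisfied exactly when the test $\bar w+r$ passes under this assignment. As $r$ ranges over $\Omega$, so does $\bar w+r$. Thus, for each $w$, at least a fraction $\operatorname{unsat}(\mathcal S)$ of the pairs $(r,w)$ is unsatisfied. □

There are still $q|\Omega|$ increasing maps. To bring their number down to a constant we use monotone expanders.

**Theorem 4 (Bourgain and Yehudayoff [8]).** *There are constants $D$ and $\kappa>0$ such that, for every sufficiently large $n$, one can construct in time $n^{O(1)}$ increasing partial maps $\mu_1,\dots,\mu_D$ from $[n]$ to $[n]$ satisfying*
$$|\mu_1(A)\cup\dots\cup\mu_D(A)|\ge(1+\kappa)|A|$$
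*for every $A\subseteq[n]$ with $|A|\le n/2$.*

**Theorem 5.** *There are constants $K$ and $\gamma>0$ for which the following is NP-hard. Given a $K$-track formula of size $N$, together with its tracks, families and ports, distinguish between the two cases:*

* *the formula is satisfiable;*
* *every assignment violates at least $\gamma N$ clauses.*

*Proof.* We reduce from circuit satisfiability, and may assume that the circuit is large. Let $\mathcal S$ be given by Theorem 3, and apply Lemma 2. By (2), the set $U$ has polynomial size. Order $\Omega$ arbitrarily, and let $\mu_1,\dots,\mu_D$ be the maps of Theorem 4 on this ordered set. For each table $k$, fix a query $c(k)$ that reads it.

For $c\in[q]$, $r\in\Omega$ and $u\in U$, introduce a block $Z_c(r,u)$ of $b$ Boolean variables. A choice of $c$ and of a position in the block gives one track, ordered as $\Omega\times U$. We impose three kinds of constraints.

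(i) For $(r,w)\in\Omega\times W$:
$$\phi_{\bar w+r}\bigl(Z_1(r,\psi_{1,r}(w)),\dots,Z_q(r,\psi_{q,r}(w))\bigr)=1.$$

(ii) For each table $k$, each $i\in[D]$, each $r$ in the domain of $\mu_i$ and each $u\in U$:
$$Z_{c(k)}(r,u)=Z_{c(k)}(\mu_i(r),u).$$

(iii) For each query $c\ne c(k_c)$ and each $(r,u)\in\Omega\times U$:
$$Z_c(r,u)=Z_{c(k_c)}(r,u).$$

**Claim 3.** *These constraints can be written as a $K$-track formula of size $N=O(|\Omega||U|)$, for a constant $K$.*

*Proof.* There are $qb$ tracks. For each string $\theta\in\{0,1\}^{qb}$, create a family indexed by the pairs $(r,w)$ with $\phi_{\bar w+r}(\theta)=0$. Its clause for $(r,w)$ states that the $qb$ variables in constraint (i) do not spell $\theta$. This family has one port in each track. Its maps are $(r,w)\mapsto(r,\psi_{c,r}(w))$, which are increasing by Lemma 2.

Write each equality of two bits in (ii) and (iii) as two implications. For (ii), create one family for each $k$, $i$, bit position and direction of implication. For (iii), create one for each $c$, bit position and direction. Each of these families is indexed by pairs $(r,u)$ and has two ports, which are distinct because their signs differ. Its maps are $(r,u)\mapsto(r,u)$ and, in case (ii), $(r,u)\mapsto(\mu_i(r),u)$. Both are increasing.

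The number of families is constant, and each has at most $|\Omega||U|$ clauses. ⌟

If $\mathcal S$ is satisfiable, take $(X_k)$ from Lemma 2 and set $Z_c(r,u)=X_{k_c}(u)$. All constraints hold.

Suppose now that $\operatorname{unsat}(\mathcal S)\ge\gamma_1$, and consider an assignment violating $\nu$ clauses, hence at most $\nu$ constraints. Let $X_k(u)$ be a most frequent value of $Z_{c(k)}(r,u)$ as $r$ varies.

Any other value is taken on a set $A\subseteq\Omega$ with $|A|\le|\Omega|/2$. By Theorem 4, at least $\kappa|A|$ pairs $(r,i)$ have $r\in A$ and $\mu_i(r)\notin A$, and each gives a violated constraint (ii). Summing over all tables, points $u$ and values, we find at most $\nu/\kappa$ triples $(k,r,u)$ with $Z_{c(k)}(r,u)\ne X_k(u)$. By (iii), at most $\nu+q\nu/\kappa$ blocks $Z_c(r,u)$ differ from $X_{k_c}(u)$.

Each block occurs in at most one constraint (i), since $\psi_{c,r}$ is injective. Therefore $(X_k)$ leaves at most $(2+q/\kappa)\nu$ pairs unsatisfied. Lemma 2 and (2) give
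$$(2+q/\kappa)\,\nu\;\ge\;\gamma_1|\Omega||W|\;\ge\;\gamma_1|\Omega||U|/3.$$
By Claim 3, $\nu\ge\gamma N$ for a constant $\gamma>0$. □

We record a consequence outside the setting of $H$-graphs. A graph has *queue number* at most $k$ if its vertices can be ordered, and its edges split into $k$ sets, so that no set contains two nested edges. Bounded queue number implies bounded twin-width [7], for which inapproximability of Maximum Independent Set was recently shown by Bonnet, Dumas and Duron [6]. The link between monotone expanders and queue layouts is due to Dujmović, Sidiropoulos and Wood [13].

**Corollary 1.** *There is a constant $k$ such that, unless P = NP, Maximum Independent Set has no PTAS on graphs whose maximum degree and queue number are at most $k$.*

*Proof.* Take a formula from Theorem 5 and create one vertex for each occurrence of a literal. Join occurrences in the same clause, and join occurrences of complementary literals. The independence number equals the largest number of simultaneously satisfiable clauses, and the degrees are at most $3K$.

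Group the vertices by family and port, and list these at most $2K^2$ groups one after another, each in its own order. No edge lies inside a group. The edges between two groups form at most two order-preserving matchings, and such a matching has no nested edges. □

## 5 Approximability of coloring problems for $H$-graphs

In Section 5.1 we turn a track formula into a family of arcs. Section 5.2 deduces the dichotomy for arbitrary hosts and treats two related problems.

### 5.1 Hardness of Coloring on circular-arc graphs

**Theorem 6.** *There is a constant $\varepsilon>0$ for which the following is NP-hard. Given a family of at most $3L$ arcs that covers every point of the circle exactly $L$ times, with intersection graph $G$, distinguish between*
$$\chi(G)=L\qquad\text{and}\qquad\chi(G)>(1+\varepsilon)L.$$

*Proof.* Let $K$ and $\gamma$ be as in Theorem 5. Take a $K$-track formula of size $N$, with families numbered $1,\dots,m$. We call its variables and clauses *agents*, so there are $N$ agents.

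**Nodes and links.** Create two nodes $s_\alpha,t_\alpha$ for each agent $\alpha$. For each literal $\ell$ of each variable, create nodes $\ell^0,\dots,\ell^m$. Add the following directed *links*.

* For each of the two literals $\ell$ of a variable $x$, add the *path of $\ell$*:
$$s_x\to\ell^0\to\ell^1\to\dots\to\ell^m\to t_x.$$
* For each clause $C$ of family $h$ and each literal $\ell$ of $C$, add $s_C\to\ell^{h-1}$ and $\ell^h\to t_C$.

**Zones.** For each track or family $\mathcal A$, let
$$S_{\mathcal A}=\{s_\alpha:\alpha\in\mathcal A\}\qquad\text{and}\qquad T_{\mathcal A}=\{t_\alpha:\alpha\in\mathcal A\}.$$
For each port $\lambda$ and each $0\le h\le m$, let $Z^h_\lambda=\{\ell^h:\ell\in\lambda\}$. These sets are the *zones*. Each inherits the order of its track or family, and there are at most $z=2K(K+3)$ of them.

Identify the circle with $[0,1)$. Place the nodes at distinct points of $(0,1)$, zone after zone, respecting the order within each zone. The zones $S_{\mathcal A}$ come first, then the zones $Z^h_\lambda$ by increasing $h$, and then the zones $T_{\mathcal A}$. Every link goes from left to right.

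**Arcs.** We use three kinds of arcs.

* A link $a\to b$ gives the *link arc* $[a,b)$.
* An agent $\alpha$ gives the *return arc* $[t_\alpha,1)\cup[0,s_\alpha)$, which runs from $t_\alpha$ to $s_\alpha$.
* For each link arc or return arc running from $a$ to $b$, we add two *fillers* $[0,a)$ and $[b,1)$.

A link arc and its fillers cover the circle exactly once. A return arc and its fillers cover it exactly twice. So every point is covered exactly $L$ times, where $L$ is the number of links plus $2N$. There are at most $3L$ arcs, and
$$2N\le L\le(4K+6)N.\tag{3}$$
Let $G$ be the intersection graph of these arcs. Clearly $\chi(G)\ge L$.

**Claim 4.** *If the formula is satisfiable, then $\chi(G)=L$.*

*Proof.* Fix a satisfying assignment and give each agent its own color. The color of a variable goes to its return arc and to the path of its *false* literal. For a clause $C$ of family $h$, choose a true literal $\ell$ of $C$. The color of $C$ goes to its return arc and to the links
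$$s_C\to\ell^{h-1}\to\ell^h\to t_C.$$
No arc is colored twice: the literal $\ell$ is not false, and it occurs in only one clause of family $h$.

Each of these $N$ color classes partitions the circle. The remaining arcs are intervals of $[0,1)$ and cover every point $L-N$ times. They can therefore be colored with $L-N$ further colors. ⌟

For the converse, consider a proper coloring with at most $(1+\varepsilon)L$ colors. The return arcs all contain the point $0$, so they have distinct colors. The *color of an agent* is that of its return arc.

Put a *checkpoint* between any two consecutive zones. Call an agent *good* if every checkpoint lies in an arc of its color. Exactly $L$ colors appear at each checkpoint, so at most $\varepsilon L$ are absent from it. Hence at most $z\varepsilon L$ agents are not good.

**Claim 5.** *If a variable is good, then the whole path of one of its literals has its color. If a clause $C$ of family $h$ is good, then the link $\ell^{h-1}\to\ell^h$ has its color for some literal $\ell$ of $C$.*

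*Proof.* Let $\alpha$ be a good agent in the track or family $\mathcal A$. Its return arc meets all fillers and all other return arcs. So the other arcs of its color are link arcs, say $[a_1,b_1),\dots,[a_k,b_k)$ from left to right.

Put $b_0=s_\alpha$ and $a_{k+1}=t_\alpha$. Then $b_i\le a_{i+1}$ for $0\le i\le k$. Moreover, $b_i$ and $a_{i+1}$ lie in the same zone, since otherwise the color would miss a checkpoint between them. The links thus trace a walk through the zones from $S_{\mathcal A}$ to $T_{\mathcal A}$. Inside a zone, the walk can only move forward.

No link leaves a zone $T_{\mathcal B}$. A link leaving $Z^h_\lambda$ ends in $Z^{h+1}_\lambda$, in the $T$-zone of family $h$, or, when $h=m$, in the $T$-zone of the track of $\lambda$.

Suppose first that $\alpha$ is a variable. Then the walk is
$$S_{\mathcal A},\;Z^0_\lambda,\;\dots,\;Z^m_\lambda,\;T_{\mathcal A}$$
for one of the two ports $\lambda$ of $\mathcal A$. Each of its links joins two nodes belonging to the same variable. Each move inside a zone keeps that variable or replaces it by a later one. The walk starts and ends at $\alpha$, so the variable never changes. The links therefore form the path of a literal of $\alpha$.

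Suppose now that $\alpha$ is a clause $C$ of family $h$. Then the walk is
$$S_{\mathcal A},\;Z^{h-1}_\lambda,\;Z^h_\lambda,\;T_{\mathcal A}$$
for a port $\lambda$ of this family. Its three links have the form
$$s_{C'}\to\lambda(C')^{h-1},\qquad\ell^{h-1}\to\ell^h,\qquad\lambda(C'')^h\to t_{C''},$$
where $C\le C'$, $\lambda(C')\le\ell\le\lambda(C'')$ and $C''\le C$. Since the map of $\lambda$ is increasing,
$$\lambda(C)\le\lambda(C')\le\ell\le\lambda(C'')\le\lambda(C).$$
Hence $\ell=\lambda(C)$, which is a literal of $C$. ⌟

For each good variable, make false the literal whose path has its color. Set the other variables arbitrarily.

Let $C$ be a good clause all of whose variables are good, and let $\ell$ be the literal given by Claim 5. One link on the path of $\ell$ has the color of $C$, so this path does not have the color of its variable. Thus $\ell$ is true and $C$ is satisfied.

A variable occurs in at most $2K$ clauses. By (3), the number of violated clauses is therefore at most
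$$2K\cdot z\varepsilon L\;\le\;2Kz(4K+6)\,\varepsilon N.$$
Choose $\varepsilon>0$ with $2Kz(4K+6)\varepsilon<\gamma$. Then a coloring with at most $(1+\varepsilon)L$ colors yields an assignment violating fewer than $\gamma N$ clauses. Together with Claim 4 and Theorem 5, this proves Theorem 6. □

### 5.2 Coloring for arbitrary hosts

We can now classify all hosts. The upper bounds below are standard and are included to complete the statement.

**Theorem 7.** *Let $H$ be a graph, and let $\varepsilon$ be the constant of Theorem 6.*

1. *If $H$ is a forest, then Coloring is solvable in polynomial time on $H$-graphs.*
2. *If $H$ has a cycle, then Coloring has a polynomial-time $(|H|+1)$-approximation on $H$-graphs. Unless P = NP, there is no $\varepsilon'<\varepsilon$ for which a polynomial-time algorithm colors every $H$-graph $G$ with at most $(1+\varepsilon')\chi(G)+o(\chi(G))$ colors. This holds even when a representation is given.*

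*Proof.* If $H$ is a forest, then $H$-graphs are chordal and can be colored optimally [19].

In any $H$-graph $G$, at most $|H|\,\omega(G)$ models contain an original vertex of $H$. The other vertices induce an interval graph. If it is nonempty, it has a vertex with fewer than $\omega(G)$ neighbors in it. So $G$, and likewise each of its induced subgraphs, has a vertex of degree less than $(|H|+1)\,\omega(G)$. Greedy coloring along a degeneracy order gives the stated ratio.

If $H$ has a cycle, then any family of arcs can be drawn on a subdivision of that cycle. The graphs of Theorem 6 are therefore $H$-graphs with known representations. They have at most $3L$ vertices, so instances with bounded $L$ can be solved by brute force. For large $L$, an algorithm as in the statement would use at most $(1+\varepsilon)L$ colors exactly when $\chi(G)=L$. □

In particular, neither bounded mim-width nor a polynomial number of minimal separators yields an approximation scheme for the chromatic number. This fails already for graphs that have both mim-width at most 2 and $O(n^2)$ minimal separators.

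Finally, we consider two related problems. In *Precoloring Extension*, a proper partial coloring must be extended to the whole graph with as few colors as possible. In *Maximum $k$-Colorable Subgraph*, the integer $k$ is part of the input, and one seeks a largest induced subgraph with chromatic number at most $k$.

**Corollary 2.** *Unless P = NP, neither of the following has a PTAS:*

1. *Precoloring Extension on interval graphs, even if each color is preassigned to at most two vertices;*
2. *Maximum $k$-Colorable Subgraph on $H$-graphs, for any fixed $H$ with a cycle.*

*Proof.* Let $G$ be a graph constructed in the proof of Theorem 6.

For the first statement, cut the circle at $0$, as in [5]. Each return arc splits into two disjoint intervals, and we precolor both with a color private to that arc. Return arcs receive distinct colors in every coloring of $G$. The optimum of the resulting instance is therefore $\chi(G)$.

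For the second statement, take $k=L$. If $\chi(G)=L$, the optimum is $|G|$. Suppose that an $L$-colorable induced subgraph omits at most $\varepsilon|G|/3\le\varepsilon L$ vertices. Giving each omitted vertex a new color shows that $\chi(G)\le(1+\varepsilon)L$. So in the second case of Theorem 6, the optimum is less than $(1-\varepsilon/3)|G|$. □
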